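\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\EWp}{\mathbb E^{\rm WP}_g}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\Mg}{\mathcal M_g}
\newcommand{\SigGOE}{\Sigma^2_{\rm GOE}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\ave}[1]{\left\langle#1\right\rangle}
\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathcal D}
\newcommand{\VV}{\mathcal V}
\newcommand{\TT}{\mathcal T}
\newcommand{\BB}{\mathcal B}
\newcommand{\dd}{\mathbf d}
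\newcommand{\ww}{\mathsf w}
\newcommand{\pp}{\mathsf p}
\newcommand{\rr}{\mathsf r}
\newcommand{\ep}{\varepsilon}
\newcommand{\HS}{{\rm HS}}
\newcommand{\far}{{\rm far}}
\newcommand{\near}{{\rm near}}

\begin{document}

\title[The CLT at all mesoscopic scales]
{The Central Limit Theorem for eigenvalues of random hyperbolic surfaces at all mesoscopic scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the Laplace eigenvalues of a Weil-Petersson random surface of genus $g$ in a smooth window of width $1/L$ about a fixed energy. Rudnick and Wigman found Gaussian fluctuations with GOE variance when $g\to\infty$ first and $L\to\infty$ afterwards. We prove this whenever $L\to\infty$ and $L=o(g)$, that is, down to the mean level spacing. This range is optimal. We also obtain Weyl's law in the bulk of the spectrum with remainder $O(g^\ep)$.
\end{abstract}

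\maketitle

\section{Introduction}

Write the Laplace eigenvalues of a closed hyperbolic surface $X$ of genus $g$ as $\lambda_j=1/4+r_j^2$. Fix $\tau>0$ and a real even function $f\neq0$ whose Fourier transform $\widehat f(x)=\frac1{2\pi}\int f(y)e^{-ixy}dy$ lies in $C_c^\infty(\R)$. With $h(r)=f(L(r-\tau))+f(L(r+\tau))$, the linear statistic of \cite{RGOE} and its Weyl term are
\[
N_{L,\tau}(X)=\sum_{j\ge0}h(r_j),\qquad \bar N=(g-1)\int_\R h(r)\,r\tanh(\pi r)\,dr .
\]
We draw $X$ from the moduli space $\Mg$ according to the Weil-Petersson probability measure, with expectation $\EWp$.

Rudnick \cite{RGOE} proved that in the iterated limit $\lim_{L\to\infty}\lim_{g\to\infty}$ the variance of $N_{L,\tau}$ tends to $\SigGOE(f)=2\int_\R|x|\widehat f(x)^2dx$, in agreement with Berry's prediction \cite{Berry}. Rudnick and Wigman \cite{RW} proved a Central Limit Theorem in the same limit. The later papers \cite{RW2,MM} also let $g\to\infty$ first. The mean spacing of the $r_j$, however, is of order $1/g$, and Random Matrix Theory predicts the same Gaussian in every window which is large compared with that spacing.

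We prove this prediction. Since $h$ may grow exponentially in $L$ on the imaginary axis, we leave out the exceptional eigenvalues at which this can happen, and set
\[
N^*_{L,\tau}(X)=\sum_{|\im r_j|\le 1/L}h(r_j).
\]

\begin{thm}\label{thm:main}
Let $L=L(g)\to\infty$ with $L=o(g)$. Then for every bounded continuous function $\phi$,
\[
\lim_{g\to\infty}\EWp\Big(\phi\Big(\frac{N^*_{L,\tau}-\bar N}{\sqrt{\SigGOE(f)}}\Big)\Big)=\frac1{\sqrt{2\pi}}\int_\R\phi(t)e^{-t^2/2}dt .
\]
\end{thm}

The condition $L=o(g)$ cannot be relaxed: if $L\gg g$ and $f\ge0$, then $N^*_{L,\tau}-\bar N$ is bounded below. Hide, Macera and Thomas \cite[Theorem 1.1]{HMT} showed that for some $c_0>0$, $\lambda_1\ge 1/4-g^{-2c_0}$ with probability tending to one. For $L\le g^{c_0}$ we have therefore omitted only $\lambda_0=0$, which gives:

\begin{cor}\label{cor:main}
If $L\to\infty$ and $L\le g^{c_0}$, then $N_{L,\tau}-\bar N-h(i/2)$ converges in distribution to a centered Gaussian of variance $\SigGOE(f)$.
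\end{cor}

This contains the theorem of \cite{RW}, as the two centerings agree in the iterated limit, see \eqref{eq:mean}. These are statements about distributions; we do not claim convergence of the variance throughout the range. The proof also shows that the spectrum is rigid:

\begin{thm}\label{thm:rigid}
Fix $\ep>0$ and a compact interval $I\subset(1/4,\infty)$. With probability tending to one, all intervals $I'\subset I$ satisfy
\[
\Big|\#\{j:\lambda_j\in I'\}-(g-1)\int_{I'}\tanh\big(\pi\sqrt{\lambda-1/4}\big)d\lambda\Big|\le g^\ep .
\]
\end{thm}

For comparison, the remainder in Monk's Weyl law \cite{Monk} is smaller than $g$ by a power of $\log g$.

The trace formula for $N_{L,\tau}$ involves geodesics of length up to $L$, far beyond the Poisson approximation used in \cite{RW}. Instead, we let $X$ perform Brownian motion in the Weil-Petersson metric, which leaves its law unchanged. The resolvent $(\Delta-s(1-s))^{-1}$ then nearly satisfies a transport equation, whose characteristics run from a neighbourhood of $s=1$ to the critical line (\S\ref{sec:transport}). We carry estimates along them, as Huang and Landon \cite{HL} did for Dyson's Brownian motion. The nonlinear terms are controlled by a quantum mixing bound in the spirit of Le Masson and Sahlsten \cite{LMS} (\S\ref{sec:local}). The martingale CLT then settles the case $L\ge g^\alpha$ (\S\ref{sec:mart}). For $L=g^{o(1)}$ we reduce to the computation of \cite{RW} by the polynomial method of \cite{CGTV,MPvH,HMT} (\S\ref{sec:slow}).

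For random covers, iterated limits were treated in \cite{Naud,Maoz,Moy}. In that model Kim and Tao \cite{KT} obtained a Weyl law with a small power saving. They remark that the polynomial method allows $L$ to be a small power of the degree, and announce work on the Weil-Petersson model. For random regular graphs, the analogue of Theorem~\ref{thm:rigid} is due to Huang, McKenzie and Yau \cite{HMY}.

\section{Background on Weil-Petersson Brownian motion}

\subsection{Generalities}
We write $U\prec V$ for $|U|\le g^{o(1)}V$. Let $A=4\pi(g-1)$ be the area of $X$, and let $M$ be the unit tangent bundle, also given mass $A$. A point $x\in M$ determines a covering $\HH\to X$, written $\alpha\mapsto x\alpha$.

A \emph{path} $p$ is a geodesic segment, identified with its homotopy class; its length is $|p|$, and the trivial loop is $1$. A $\pi_1$-invariant kernel on the universal cover is a function $K(p)$ of paths, and $\sum_pK(p)$, summed over paths from $x$ to $y$, is a kernel on $X$. For nonnegative kernels, $K^2$ is the pointwise square and $K*K'$ is the composition.

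View tensors as functions on $M$ of integer weight. Normalize the raising and lowering operators $D,\bar D$ so that $D^*=-\bar D$ and, on functions, $\Delta=-\bar DD$ and $\bar DD^2=-D(\Delta+2)$. With $\dd=(D,\bar D)^t$ we have $\Delta=\frac12\dd^*\dd$.

A tangent vector to $\Mg$ is a holomorphic quadratic differential: $q$ has weight $2$ and $\bar Dq=0$. We scale the Weil-Petersson metric to be $\int_X|q|^2$. This is the quotient of the $L^2$ metric on hyperbolic metrics, the horizontal directions being the traceless divergence-free tensors \cite{Tromba}. Along the horizontal lift of a curve the area form is constant and, transporting frames by symmetric maps, $\dot D=q\bar D$. Thus
\[
\dot\dd=\mathbf q\dd,\qquad \dot\Delta=\dd^*\mathbf q\dd,\qquad \ddot\Delta=\dd^*(\dot{\mathbf q}+2|q|^2)\dd,\qquad
\mathbf q=\begin{pmatrix}0&q\\ \bar q&0\end{pmatrix}.
\]
Differentiating $\bar Dq=0$ gives $\bar D\dot q=-D|q|^2$. Along a geodesic $\dot q$ is orthogonal to the holomorphic differentials, so $\dot q=D^2(\Delta+2)^{-1}|q|^2$.

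Let $(q_a)$ be a real orthonormal basis, and $\partial_a$ the derivative along the lifted geodesic with velocity $q_a$. Put $\nabla=(\partial_a)_a$ and $\LL=\frac12\sum_a\partial_a^2$. These act also on kernels, the points being held fixed, and commute with integration over $X$. We have $\sum_aq_a(x)q_a(y)=0$ and $\sum_aq_a(x)\bar q_a(y)=2B(x,y)$, where $B$ is the Bergman kernel. In frames parallel along $p$,
\[
B=\sum_pB_0(p),\qquad B_0(p)=\frac3{4\pi}\cosh^{-4}(|p|/2).
\]
Hence
\begin{equation}\label{eq:var}
\Delta_a:=\partial_a\Delta=\dd^*\mathbf q_a\dd,\qquad \LL\Delta=\dd^*(2B(x,x)-\mathbf m)\dd,
\end{equation}
where $\mathbf m$ is the off-diagonal Hermitian matrix with upper entry $-D^2(\Delta+2)^{-1}B(x,x)$. If the systole is bounded below, then $B$, $\mathbf m$ and their derivatives are bounded, and the variation formulas for arc length give
\begin{equation}\label{eq:length}
\big|\nabla|p|\big|+\big|\LL|p|\big|\ll|p| .
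\end{equation}
Also, the supremum of $|q|$ over the unit ball about $x$ has $L^2(dx)$ norm $\ll\|q\|_2$.

Let $X_t$ be the stationary diffusion with generator $\LL$. It is reversible, so Lipschitz functions $u$ on $\Mg$ satisfy the maximal inequality \cite[Lemma 1.12]{KV}
\begin{equation}\label{eq:KV}
\Prob\Big(\sup_{0\le t\le T}|u(X_t)|\ge1\Big)^2\ll\EWp(u^2+T|\nabla u|^2).
\end{equation}
Uniformly in $g$, we have $\Prob(\sys\le\delta)\ll\delta^2$ \cite{Mir}, and $\sqrt{\sys}$ is Lipschitz where $\sys\le1$ \cite{Wolpert}. So $\{\sys\le\delta\}$ has a cutoff function of energy $O(\delta)$. In particular the diffusion never leaves $\Mg$.

\subsection{Good surfaces}
Let $\mathsf n(x,y;r)$ count the paths from $x$ to $y$ of length at most $r$. Let $\mathsf l(x;r)$ count the nontrivial loops at $x$ of the form $p\,p'p^{-1}$ with $|p|+|p'|\le r$.

\begin{lem}\label{lem:good}
Fix $T,\delta>0$. For large $g$, with probability $1-O_T(\sqrt\delta)$, all the surfaces $X_t$, $-2T\le t\le0$, satisfy the following, uniformly in $x,y$.
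\begin{itemize}
\item[(G1)] $\sys\ge\delta$ and $\lambda_1\ge10^{-3}$.
\item[(G2)] $\mathsf n(x,y;r)\prec1+e^r/g$ for all $r$, and $\mathsf n(x,y;r)\ll1+r$ for $r\le\frac1{10}\log g$.
\item[(G3)] $\mathsf l(x;r)\prec1+e^r/g$ for $r\le\log^2g$.
\item[(G4)] $\int_Xe^{-\nu\inj(x)}dx\ll_\nu1$ for every $\nu>2$.
\end{itemize}
\end{lem}

\begin{proof}
We first treat a single surface with $\sys\ge\delta/2$. By \cite{Mir}, $\lambda_1\ge0.002$ with probability $1-o(1)$. We use two standard consequences of Mirzakhani's integration formula and the volume bounds in \cite[\S3]{Mir}, \cite[\S3]{MP}. The expected number of simple closed geodesics with length in $[\ell,\ell+1]$ is $\ll e^\ell$. The expected number of connected geodesic subsurfaces with Euler characteristic $-k$ and boundary length at most $\ell$ is
\begin{equation}\label{eq:sub}
\ll_k(1+\ell)^{O_k(1)}e^{\ell/2}g^{-k}.
\end{equation}

The shortest loop at $x$ is homotopic to a simple geodesic $\gamma$, and $2\inj(x)\ge\ell_\gamma+2d(x,\gamma)-O(1)$. So the integral in (G4) is $\ll\sum_{\gamma\text{ simple}}\ell_\gamma e^{-\nu\ell_\gamma/2}$, which has bounded mean.

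For a connected geodesic graph in $X$, let $S$ be the union of a regular neighbourhood with all complementary discs and annuli. Adding an edge raises $-\chi(S)$ by at most one. Adding a path which is not homotopic into $S$ raises it by at least one, since otherwise $S$ would grow only by collars. Start with one path from $x$ to $y$ of length at most $r$, and keep adding such paths, edge by edge, while some of them is not homotopic into $S$. Either we meet an $S$ with $\chi(S)=-k$ and boundary length at most $2(k+2)r$, or the process stops earlier and all the paths are homotopic into $S$.

For $k=1$ and $r=\frac16\log g$, \eqref{eq:sub} excludes the first alternative with probability $1-o(1)$. Then $S$ is a disc or an annulus, so $\mathsf n\ll1+r$ in this range. This is the tangle-free property of \cite{MT}.

For $r=(1-\theta)\log g$ and $k>2/\theta$, \eqref{eq:sub} again excludes it. The paths then stay within bounded distance of the convex core of $S$ and the segments joining $x,y$ to the core. This set is covered by $O_k(\log g)$ unit balls. Each path is thus homotopic to a chain of $O(1)$ paths of length at most $\frac16\log g$ between centers of these balls, whence $\mathsf n(x,y;r)\le(\log g)^{O(1)}$. The same argument, adding the graphs $p\cup p'$, bounds $\mathsf l(x;r)$.

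For $r'>r$, cut off an initial piece of length $r'-r+1$ and move its endpoint to one of $O(e^{r'-r})$ points of a net. In the case of $\mathsf l$ we cut from $p$, and if $p$ is too short we remove all of it and use the bound for $\mathsf n$.

Finally, in the $\delta/2$-thick part, surfaces at small Weil-Petersson distance $\rho$ are related by an area preserving $e^{O_\delta(\rho)}$-bi-Lipschitz map. So if a $\delta$-thick surface violates one of our bounds, with slightly relaxed parameters, then all surfaces in a ball of fixed radius about it violate the original bound. Apply \eqref{eq:KV} to a function of the distance to the set of such surfaces, and to the cutoff of $\{\sys\le\delta\}$. For (G2) and (G3) let $\theta\to0$ slowly. For (G4) take $\nu=2+1/j$, with constants so large that the failure probability is at most $2^{-j}\delta$.
\end{proof}

We call such surfaces \emph{good}, and consider only good surfaces in \S\S\ref{sec:transport}--\ref{sec:mart}. Implied constants may depend on $\delta$. By (G2),
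\begin{equation}\label{eq:subexp}
\mathsf n(x,y;r)\ll_\theta e^{\theta r}\qquad(\theta>0,\ r\le\log g).
\end{equation}
We will use the weight
\[
\Omega(x,y)=\frac1A+\sum_p\Omega_0(|p|),\qquad\Omega_0(d)=\frac1{(1+d^2)^2\cosh d}.
\]
On $\HH$, $\Omega_0$ is integrable and $\Omega_0*\Omega_0\ll\Omega_0$. So $\Omega$ is bounded, has bounded row integrals, and $\Omega*\Omega\ll\Omega$. By \eqref{eq:length} and (G2), $|\nabla\Omega|+|\LL\Omega|\prec\Omega$. A positive function is \emph{slowly varying} if it changes by a bounded factor on unit balls.

\section{Reduction to a transport equation}\label{sec:transport}

\subsection{The hyperbolic plane}
Let $z=s(1-s)$ with $s$ bounded and $\sigma=\re s>1/2$. Let $R$ and $R_0$ be the resolvents $(\Delta-z)^{-1}$ on $X$ and on its universal cover. As a function of distance, $R_0(d)=C(s)e^{-sd}(1+O(e^{-2d}))$, and this expansion may be differentiated. For an operator $K$ put
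\[
\VV[K]=\sum_a\Delta_aK\Delta_a=\dd^*(B\circ\dd K\dd^*)\dd,\qquad
B\circ G=\operatorname{diag}(2BG_{22},2\bar BG_{11}),
\]
with pointwise products of kernels in the last formula. Both resolvents satisfy
\begin{equation}\label{eq:res}
\partial_aR=-R\Delta_aR,\qquad\LL R=R(\VV[R]-\LL\Delta)R .
\end{equation}
Let $G_0$ be the kernel of $\dd R_0\dd^*$ at distinct points. Each diagonal entry of $\dd R_0\dd^*$ is the identity plus a kernel with a logarithmic singularity. The identity cancels the term $2B(x,x)$ in \eqref{eq:var}. So on the universal cover
\begin{equation}\label{eq:cover}
\LL R_0=R_0\big(\VV_0+\dd^*(\mathbf m+\mathbf k)\dd\big)R_0,
\end{equation}
where $\VV_0=\dd^*(B_0\circ G_0)\dd$ and $\mathbf k(p)=\sum_{p'\ne p}B_0(p')\circ G_0(p)$. Here $p'$ runs over paths with the same endpoints as $p$.

\begin{lem}\label{lem:plane}
Let $c=z(1-2s)/\pi$. Then
\[
R_0\VV_0R_0=c\,\partial_zR_0+c_1R_0+U,
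\]
where the scalar $c_1$ and the integrable radial kernel $U$ are holomorphic in $\sigma>1/4$, and $U$ and its derivatives are $O(e^{-2d})$ for $d\ge\delta$.
\end{lem}

\begin{proof}
By the chain rule, $\LL R_0=\frac12|\nabla|p||^2R_0''+(\LL|p|)R_0'$. Apply \eqref{eq:cover} on surfaces whose systole tends to infinity, so that $\mathbf m,\mathbf k\to0$. We get $R_0\VV_0R_0=\mathsf aR_0''+\mathsf bR_0'$, where $\mathsf a(d),\mathsf b(d)$ are the limits of the two coefficients. Since $\partial_a|p|=-\int_p\re q_a$,
\[
\mathsf a(d)=\frac3{8\pi}\int_0^d\!\!\int_0^d\cosh^{-4}\Big(\frac{u-v}2\Big)du\,dv=\frac d\pi+\text{const}+O(e^{-2d}).
\]
The deformation preserves area and curvature, so the integral of $\phi(|p|)$ over paths starting at $x$ does not vary, for $\phi\in C_c^\infty(0,\infty)$. Hence $\int(\mathsf a\phi''+\mathsf b\phi')\sinh d=0$, that is $\mathsf b=\mathsf a'+\mathsf a\coth d$. Therefore
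\[
R_0\VV_0R_0=-z\mathsf aR_0+\mathsf a'R_0'=\Big(-\frac{zd}\pi+\text{const}\Big)R_0+O(e^{-2d}).
\]
The function $c\,\partial_zR_0=\frac z\pi\partial_sR_0$ has an expansion of the same form.
\end{proof}

Equivalently,
\begin{equation}\label{eq:V0}
\VV_0=c+c_1(\Delta-z)+(\Delta-z)^2U .
\end{equation}
The kernels here are summable at infinity, so the identity descends to $X$.

\subsection{Characteristics}
We move $s$ by $\dot s=-z/\pi$, that is $\dot z=-c$. Let $\DD$ be $\LL$ plus the derivative along this flow, so that $\DD=\LL-c\,\partial_z$ on holomorphic functions. By It\^o's formula, $\Xi(X_t,s_t)$ has drift $\DD\Xi$ and quadratic variation $|\nabla\Xi|^2dt$.

Under the flow, $(1-s)/s$ is multiplied by $e^{t/\pi}$. So
\[
\eta=-\pi\log|(1-s)/s|
\]
decreases at unit speed and vanishes on the critical line, while $s\to1$ as $\eta\to\infty$. Fix a compact interval of frequencies $\tau>0$. Let $\mathcal S$ consist of the points with $0<\eta\le T$ on the characteristics ending at the points $\frac12\pm i\tau$. On $\mathcal S$ we have $\eta\asymp\sigma-\frac12\asymp|\im z|$. Fix $0<\ep\le10^{-3}$. We will choose $T$ in terms of $\ep$ alone. Put
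\[
\psi=(A\eta)^{-1/2},\qquad\psi_0=g^{-1/2+\ep},\qquad\ell_0=(1-\ep)\log g .
\]

\subsection{An expansion}
Call $p$ \emph{short} if $|p|\le\ell_0+1$ and \emph{long} if $|p|\ge\ell_0$. Let $\chi(p)$ be a fixed smooth function of $|p|-\ell_0$, equal to $1$ unless $p$ is long and to $0$ unless $p$ is short. Write
\[
R=P+W,\qquad P=\sum_p\chi(p)R_0(p).
\]
The kernel $W$ is smooth. We have $\VV[P]-\LL\Delta=\VV_0+b$, where
\[
b=\dd^*\mathbf b\dd,\qquad\mathbf b=\mathbf m+\sum_p\chi\mathbf k+\mathbf e .
\]
Here $\mathbf e$ collects $-\sum(1-\chi)B_0\circ G_0$ and the terms containing derivatives of $\chi$. By (G2), $\mathbf e\prec e^{-\ell_0/2}\Omega$.

If $p\ne p'$ have the same endpoints, one of which is $u$, then $|p|+|p'|\ge2\inj(u)$. Hence \eqref{eq:subexp} and (G4) give a slowly varying function $\iota$ on $X$ with
\begin{equation}\label{eq:iota}
\sum_{p\ne p'\text{ short}}e^{-|p|/2}\ll\iota(u)e^{|p'|/2},\qquad
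\|\iota\|_\nu\ll_\nu1\quad(\nu>2),\qquad\|\iota\|_2\prec1 .
\end{equation}
We take $\iota=\inf_\theta C_\theta e^{-(1-\theta)\inj}+\Omega*e^{-2\inj}+e^{-\ell_0}$. Then also $\mathbf m\ll\iota$, and
\begin{equation}\label{eq:b}
(\mathbf b-\mathbf m)(u,v)\ll\min(\iota(u),\iota(v))\,\Omega(u,v)
\end{equation}
up to a logarithmic singularity at $u=v$.

From \eqref{eq:res} and \eqref{eq:V0} we obtain
\begin{align}
\partial_aW&=-R\Delta_aW-W\Delta_aP+E_a,\label{eq:noise}\\
\DD W&=c_1W+R\VV[W]R+RbW+WbP+E,\label{eq:drift}
\end{align}
with $E_a=-P\Delta_aP-\partial_aP$ and $E=PbP-\DD P+c_1P+\sum_pU$.

\begin{lem}\label{lem:E}
Uniformly for $\sigma\ge1/2$, we have $|E|^2+\sum_a|E_a|^2\prec e^{-\ell_0}$ pointwise.
\end{lem}

\begin{proof}
These kernels are holomorphic in $\sigma>1/4$ and bounded there by $g^{O(1)}$. (Near the diagonal, use that the integral of $\phi(u)/((u-x)(u-y))$ over a disc is bounded for Lipschitz $\phi$.) By the two-constants theorem it suffices to treat $\sigma\ge\frac12+\frac1{\log g}$. Paths longer than $\log^3g$ are then negligible, and we discard them. For $\rho(p)=e^{-|p|/2}$ we now have, by integration on $\HH$ and (G2),
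\[
\int\rho^2\prec1,\qquad\rho*\rho\prec\rho,\qquad\rho^2*\rho^2\prec\rho^2,\qquad
\sum_{p\text{ short}}1\prec1,\qquad\sum_{p\text{ long}}\rho^2\prec e^{-\ell_0}.
\]
Put $K=(\sum_p\rho^2)^{1/2}$, so $\|K(x,\cdot)\|_2\prec1$. The term $\mathbf e$, the tail of $\sum U$, and the terms where $\nabla$ or $\LL$ falls on $\chi$ are all $\prec e^{-\ell_0/2}$.

By \eqref{eq:cover} and Lemma~\ref{lem:plane}, what remains are differences
\[
P\dd^*\mathbf v\dd P-\sum_p\chi(p)\,(R_0\dd^*\mathbf v\dd R_0)(p),\qquad\mathbf v=\mathbf q,\ \mathbf m,\ \mathbf k,
\]
where in the first term $\mathbf k$ stands for $\sum\chi\mathbf k$. Expand both terms in broken paths $p=p_1p_3$, or $p=p_1p_2p_3$ with vertices $x,u,v,y$. They cancel unless
\begin{center}
(a) $p$ is long and all $p_i$ are short, \quad or \quad (b) $p$ is short and some $p_i$ is long.
\end{center}
The local singularities of the surviving terms are integrable, and we integrate them out over unit balls.

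\emph{The cases $\mathbf v=\mathbf q,\mathbf m$.} By \eqref{eq:iota} it suffices to bound $\sum\rho(p_1)\rho(p_3)$ in $L^2(du)$. In (a) there are $\prec1$ terms, so the squared norm is $\prec\sum_{p\text{ long}}\rho^2*\rho^2\prec e^{-\ell_0}$. In (b) there are $\prec1$ choices of $p$, and for each of them $p_1$ and $p_3$ determine one another. Cauchy-Schwarz bounds the sum by $g^{o(1)}e^{-\ell_0/2}(K(x,u)+K(u,y))$, which suffices.

\emph{The case $\mathbf v=\mathbf k$.} We must bound $\iint\sum\rho(p_1)\rho(p_2)\rho(p_3)e^{-2|p'|}\,du\,dv$, where $p'\ne p_2$ joins $u$ to $v$.

In (b) with $p_2$ short, the same use of Cauchy-Schwarz together with \eqref{eq:iota} gives
\[
\prec e^{-\ell_0/2}\iint\iota(u)\Omega(u,v)(K(x,u)+K(v,y))\prec e^{-\ell_0/2}.
\]

In (b) with $p_2$ long, fix $p$ and lift to $\HH$. Put $2\nu=d(u,v)+d(v,y)-d(u,y)$ and $2\nu'=d(x,u)+d(u,v)-d(x,v)$. Then $\nu+\nu'\ge\ell_0-|p|$, so by symmetry assume $\nu\ge(\ell_0-|p|)/2$. We have $\rho(p_2)\rho(p_3)=e^{-\nu}e^{-d(u,y)/2}$, and $v$ is within $\nu+O(1)$ of $[u,y]$. For fixed $u$, the points $v$ with $n\le\nu\le n+1$ therefore cover $X$ with multiplicity $\prec1+e^n/g$. As $\sum e^{-2|p'|}\ll\Omega$, integration in $v$ gives $\prec e^{-(\ell_0-|p|)/2}e^{-d(u,y)/2}$. Integration in $u$, using $\rho*\rho\prec\rho$, gives $\prec e^{-\ell_0/2}$.

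In (a) we may assume $j=|p'|\le10\log g$. Lift $p_1p'p_3$ to $\HH$, so that $p_2=[u,\gamma v]$ and $p=[x,\gamma y]$ with $\gamma\ne1$. Let $\ell$ be the translation length of $\gamma$, and $\bar u,\bar v$ the projections of $u,v$ to its axis. Put $d_x=d(x,\bar u)$ and $d_y=d(y,\bar v)$. Then
\[
\ell_0\le d_x+d_y+\ell+j,\qquad\ell_0+1\ge|p_2|\ge\ell+d(u,\bar u)+d(v,\bar v)-j-O(1).
\]
So the summand is
\[
\ll e^{-(\ell+j)/2}\cdot e^{-j}\cdot\rho(p_1)e^{-d(u,\bar u)/2}\cdot\rho(p_3)e^{-d(v,\bar v)/2}.
\]
Fix the integer parts of $d_x,d_y,\ell,j$, and apply Cauchy-Schwarz to the last two factors with weight $e^{-j}$. In the first resulting integral there are $\prec1$ choices of $p_3$, and the integral of $e^{-j}$ over $(v,p')$ is $O(1)$. By (G3) there are $\prec1+e^{d_x+\ell}/g$ choices of $\gamma\in\pi_1(X,x)$. For each, $\bar u$ lies in $\prec1$ unit intervals, so the integral over $u\in\HH$ is $\prec e^{-d_x}$. The second integral is symmetric. The total is
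\[
\prec e^{-(\ell+j)/2}\big(e^{-d_x}+e^\ell/g\big)^{1/2}\big(e^{-d_y}+e^\ell/g\big)^{1/2}\ll e^{-\ell_0/2}.\qedhere
\]
\end{proof}

\subsection{Majorants}
Let $s\in\mathcal S$. Let $\pp=\sum_{|p|\le\ell_0+5}e^{-\sigma|p|}$, and let $\mathsf s\le\psi_0$ be the part of this sum with $|p|\ge\ell_0-5$. Put
\[
\ww^2=\Omega*(|W|^2+\mathsf s^2)*\Omega,\qquad\rr=\pp+\ww,\qquad\omega(x)=\ww(x,x).
\]
Then $\ww$ is slowly varying and $\Omega*\ww^2\ll\ww^2$. The kernel $(\Delta-z)W$ and its derivatives are $O(\mathsf s)$. By elliptic regularity, $W$ and its derivatives in $x,y$ are $O(\ww)$. The kernels $P$ and $\dd P$ are $O(\pp)$ after integration over unit balls.

By (G2) and \eqref{eq:subexp}, $\pp^2\prec\Omega$, and the rows of $\pp$ are bounded in $L^\nu$ for $2<\nu\le\infty$. Moreover
\[
\pp*\pp\ll\eta^{-1}\sum_{|p|\le2\ell_0+10}(1+|p|)e^{-|p|/2},
\]
and paths longer than $\log g$ contribute $\prec g^{-\ep}$ to this sum. So its rows are bounded in $L^{n/2}$ for $n\ge8/\ep$, and Young's inequality gives
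\begin{equation}\label{eq:p}
\|\pp\|_{2\to n}^2\ll1/\eta\qquad(8/\ep\le n\le\infty).
\end{equation}
The Ward identity $RR^*=\im R/\im z$ now yields
\begin{equation}\label{eq:ward}
\int\rr(x,y)^2dy\ll\frac{1+\Omega*\omega(x)}\eta,\qquad
\|R\dd^*\|^2_{2\to n}\ll\frac{1+\|W\|_n}\eta\quad(4<n<\infty).
\end{equation}
For the second bound we used $\|\im R\|_{n'\to n}\ll1+\|W\|_n$, the resolvent identity at $z$ and $-1$, and the Sobolev inequality.

Put $\mathcal N=\rr^2*\ww^2+\ww^2*\rr^2$. By \eqref{eq:noise}, \eqref{eq:b} and Cauchy-Schwarz,
\begin{gather}
|\nabla W|^2\ll\mathcal N+\psi_0^2,\qquad
\mathbf b\dd W(u,y)\ll\iota(u)\ww(u,y),\qquad
RbW+WbP\prec\mathcal N^{1/2},\label{eq:pt}\\
\|(B\circ\dd W\dd^*)\dd R(\cdot,y)\|_2^2\ll(\rr^2*\omega^2)(y).\label{eq:pt2}
\end{gather}
The middle bound in \eqref{eq:pt} holds also for the transpose of $\mathbf b$. We measure $W$ in the two norms
\[
Y=\|W\|_\far=\Big(\frac1{A^2}\iint|W|^8\Big)^{1/8},\qquad
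Z=\|W\|_\near=\Big(\frac1A\iint\Omega|W|^4\Big)^{1/4}.
\]
By Jensen's inequality, $\|\ww\|_\far\ll Y+\psi_0$ and $A^{-1/4}\|\omega\|_4\ll\|\ww\|_\near\ll Z+\psi_0$.

\subsection{The trace}
Let $F(s)=\int_X(R-R_0)(x,x)dx$, so that $(2s-1)F$ is the logarithmic derivative of the Selberg zeta function. Up to a constant, $F$ is the Stieltjes transform in $z$ of the eigenvalue counting measure minus $A\varrho(\lambda)d\lambda$, where $\varrho(\frac14+r^2)=\tanh(\pi r)/4\pi$.

\begin{lem}\label{lem:trace}
There are functions $\Phi_a,Q$, holomorphic in $s\in\mathcal S$, with
\[
\partial_aF=-\partial_z\Phi_a,\qquad\DD(cF)-c\,\partial_zQ\prec1,
\]
\[
\sum_a|\Phi_a-\Tr\Delta_aW|^2\prec1,\qquad
Q-\frac12\sum_a\Tr(\Delta_aW\Delta_aW)\prec A^{1/2}(Z+\psi_0).
\]
In particular, $|Q|+\sum_a|\Phi_a|^2\ll A(Z+\psi_0)^2$.
\end{lem}

\begin{proof}
We compute for large $\sigma$, where $F=\int_X\sum_{p\ne1}R_0(p)$, and continue analytically. We ignore terms $\int_X\sum_{p\ne1}O(e^{-2|p|})$, which converge for $\sigma\ge1/2$ and are $\prec1$ by (G4). Put
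\[
G^\circ(p)=\sum_{p'\ne p}G_0(p'),\qquad\{B,G,G'\}=2BG_{22}G'_{22}+2\bar BG_{11}G'_{11}.
\]
Sum \eqref{eq:res} and \eqref{eq:cover} over nontrivial loops, integrate, and unfold using $R_0R_0=\partial_zR_0$. This gives the first identity with $\Phi_a=\int\tr(\mathbf q_aG^\circ(1))$, and
\[
\DD F=c_1F+\partial_z\!\int\tr(\mathbf mG^\circ(1))+\iint\sum_p\sum_{p',p''\ne p}\{B_0(p'),G_0(p),\partial_zG_0(p'')\}.
\]
The restriction $p''\ne p$ may be dropped. Indeed, an integrable invariant kernel $k$ of weight $2$ acts on holomorphic quadratic differentials by a scalar. These form a space of dimension $3g-3=AB_0(1)$, and therefore $\iint\sum_{p'\ne p}B_0(p')k(p^{-1})=0$.

After this, the terms with $p''\ne p'$ combine with the $\mathbf m$ term to give $\partial_zQ$, where
\[
Q=\int\tr(\mathbf mG^\circ(1))+\frac12\iint\sum_p\{B_0(p),G^\circ(p),G^\circ(p)\}.
\]
The terms with $p''=p'$ give $\int\sum_{p\ne1}((\partial_z\VV_0)R_0)(p)$, which is $(\partial_zc-c_1)F$ by \eqref{eq:V0}. Thus $\DD F=(\partial_zc)F+\partial_zQ$, which is the second assertion.

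By \eqref{eq:iota}, for $p$ starting at $u$ we have $G^\circ(p)-\dd W\dd^*\ll\min(1,\iota(u)e^{|p|/2})$ for the entries that occur, up to a logarithmic singularity. The square of this bound, summed and integrated against $|B_0(p)|$, is $\prec1$. The remaining assertions follow from the inequalities of Bessel and Cauchy-Schwarz.
\end{proof}

\section{A local law}\label{sec:local}

Let $\mathsf t$ be the first time after $-2T$ at which $X_t$ is not good. From now on we stop the process at $\mathsf t$. Probabilities and moments $\|\cdot\|_{(k)}=(\E|\cdot|^k)^{1/k}$ at time $t$ are taken on the event $t<\mathsf t$.

\begin{prop}\label{prop:local}
For each $k$, uniformly for $-T\le t\le0$ and $s\in\mathcal S$ with $A\eta$ larger than a constant,
\[
\|Y\|_{(k)}+\|Z\|_{(k)}\ll\psi+g^{-1/2+7\ep}.
\]
\end{prop}

The proof takes up \S\S\ref{sec:away}--\ref{sec:close}. We use that for the norm of an $L^n$ space and $k\ge n\ge2$,
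\begin{equation}\label{eq:ito}
\DD\|W\|^k\le k\|W\|^{k-1}\|\DD W\|+C\|W\|^{k-2}\|\nabla W\|^2 .
\end{equation}

\subsection{Away from the critical line}\label{sec:away}
By (G1), $(s-1)W$ and $(s-1)F$ are holomorphic and bounded by $g^{O(1)}$ in $|s-1|<10^{-4}$. In the sector $\sigma-1\ge|s-1|/2$ their path sums converge, and (G2), (G4) give $(s-1)W\prec e^{-\ell_0}$ and $(s-1)F\prec1$. The harmonic measure of the sector tends to one as $s\to1$. So by the two-constants theorem we can choose $T=T(\ep)$ such that
\begin{equation}\label{eq:start}
|W|\le\psi_0,\qquad|F|\le g^\ep\qquad(T/2\le\eta\le T).
\end{equation}

Fix $n\ge8/\ep$, put $\hat Y=\|W\|_n+g^{-1/2+2\ep}$, and suppose $\|W\|_n\le1$. Then $\|\ww\|_n$, $\|\omega\|_n$ and $\sup\ww$ are $O(\hat Y)$. By \eqref{eq:ward} and Schur's test, $\rr^2$ has norm $O(1/\eta)$ on every $L^\nu$. Now \eqref{eq:p}--\eqref{eq:pt2} give
\[
\|\nabla W\|_n^2\ll\hat Y^2/\eta,\qquad\|R\VV[W]R\|_n\ll\hat Y/\eta,\qquad\|RbW+WbP\|_n\ll\hat Y/\sqrt\eta .
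\]
For the last bound we used $\|\iota\,\ww(\cdot,y)\|_2\ll\|\ww(\cdot,y)\|_n$, from \eqref{eq:iota}.

So for a suitable $C$, the process $\eta^C(\|W\|_n^k+g^{k(-1/2+2\ep)})$ is a supermartingale along a characteristic until $\|W\|_n$ reaches $1$. Start it at $\eta=T$ and take $k$ large. We conclude that for every $K$ there is $\ep_1>0$ such that, for each $t$ and $s$,
\begin{equation}\label{eq:crude}
\Prob\big(\sup\ww>g^{-1/2+3\ep}\big)\le g^{-K}\qquad(\eta\ge g^{-2\ep_1}).
\end{equation}

\subsection{Quantum mixing}
To go further we must improve the growth rate $C/\eta$ to a small multiple of $1/\eta$. Assume $\eta\le g^{-\ep_1}$ and
\begin{equation}\label{eq:H}
Y,Z\le\psi^{9/10}.
\end{equation}
Here $o(\cdot)$ refers to $g\to\infty$ and $A\eta\to\infty$. We write $\|\cdot\|_{\bar n}$ for $L^n$ norms with respect to probability measures. Let $\Pi$ be the projection onto constants, and $\varphi(\alpha,\alpha')$ the spherical function on $\HH$ with eigenvalue $\re z_1$, equal to $1$ on the diagonal.

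\begin{lem}\label{lem:mix}
Let $s_1,s_2$ satisfy \eqref{eq:H}, with $\eta_1\asymp\eta_2\asymp\eta$ and $z_1-z_2\ll\eta$. Put $\kappa_{12}=A^{-1}\Tr R_1R_2$, where $R_i=R(s_i)$. Let $\TT$ be the operator on $M$ with kernel $W_1(x\alpha_1,u\beta_1)W_2(x\alpha_2,u\beta_2)$. Then for $n=2,4$ we have $\|\ww_i^2\|_{n\to n}\ll1/\eta$, and
\[
\|\TT-\kappa_{12}\varphi(\alpha_1,\alpha_2)\varphi(\beta_1,\beta_2)\Pi\|_{n\to n}=o(1/\eta).
\]
This holds locally uniformly in $\alpha_i,\beta_i\in\HH$, and may be differentiated in these variables.
\end{lem}

\begin{proof}
Let $\BB$ be the set where some $\Omega*\omega_i>\psi^{1/2}$, or $\inj\le\frac1{10}\log g$. By \eqref{eq:H} and (G4) it has relative measure $O(\psi)$. H\"older's inequality gives
\[
\|\ww^2*(1_\BB a)\|_{\bar4}\le A\|\ww\|_\far^2\|1_\BB a\|_{\overline{4/3}}\ll\eta^{-1}\psi^{1/20}\|a\|_{\bar2}.
\]
Thus $\ww^21_\BB$ has norm $o(1/\eta)$ on $L^2$ and $L^4$, and so has $1_\BB\ww^2$ on $L^2$. For $1_\BB\ww^2$ on $L^4$, interpolate the $L^{4/3}$ norm of each row between $L^1$ and $L^4$ and use \eqref{eq:ward}. This gives the bound
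\[
A\big(\psi^2\|1_\BB(1+\Omega*\omega)\|_{\bar4}\big)^{2/3}\|\ww\|_\far^{2/3}\ll\eta^{-1}\psi^{1/10}.
\]
Off $\BB$, the row and column integrals of $\ww^2$ are $O(1/\eta)$. This proves the bound for $\ww^2$. It follows that the derivatives of $\TT$ in $\alpha_i,\beta_i$ have norm $O(1/\eta)$, so the statement about derivatives follows from the rest. By interpolation with $L^\infty$ off $\BB$, it remains to treat $n=2$.

Since $\pp^2\prec\Omega$, replacing $W_i$ by $R_i$ changes $\TT$ by $\prec\eta^{-1/2}$ in norm. Let $J_\alpha:L^2(X)\to L^2(M)$ be the isometry $J_\alpha\phi(x)=\phi(x\alpha)$. After the replacement,
\[
\int a_1\,\TT a_2=\Tr(K_1R_1K_2R_2),\qquad K_1=J_{\alpha_2}^*a_1J_{\alpha_1},\quad K_2=J_{\beta_1}^*a_2J_{\beta_2}.
\]
If $a_1=a_2=1$, then $K_1,K_2$ are spherical functions of $\Delta$. Freezing them at $\re z_1$ gives the main term, with error
\[
\ll\sum_j(1+\lambda_j)^{-1}|\lambda_j-z_2|^{-1}\ll A\eta^{-1/2}.
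\]

By symmetry and the bounds on $\BB$, it remains to consider unit vectors $a_1,a_2$ supported off $\BB$, with $\int a_1=0$. By \eqref{eq:ward}, $\|K_iR_i\|_\HS\ll\eta^{-1/2}$. Fix a large $\Lambda$. Let $\vartheta(\lambda)$ be a real window function like $h$, of width $1/\Lambda$ and equal to $1$ at $\re z_1$. Then $\|K_2R_2(1-\vartheta(\Delta))\|_\HS\ll_\Lambda1$, so
\[
|\Tr(K_1R_1K_2R_2)|\ll\eta^{-1/2}\big(\|\vartheta(\Delta)K_1R_1\|_\HS+O_\Lambda(1)\big).
\]
By the Ward identity,
\[
\im z_1\,\|\vartheta(\Delta)K_1R_1\|^2_\HS=\iint a_1(x)\overline{a_1(x')}\,\im R_1(x\alpha_1,x'\alpha_1)\,\vartheta^2(\Delta)(x\alpha_2,x'\alpha_2).
\]
On $\HH$ the kernel of $\vartheta^2(\Delta)$ has range $O(\Lambda)$, and it is $\ll\Lambda^{-1}(1+d)e^{-d/2}$ by spherical inversion. Unfold by writing $x'=x\gamma$, with $\gamma$ in a compact subset of ${\rm PSL}_2(\R)$. As $x\notin\BB$, we may replace $\im R_1$ by $\im R_0(s_1)$ at a cost $o(1)$. The right side is then
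\[
\ll\Lambda^{-1}\int(1+d)e^{-d}\,|(a_1,\gamma a_1)|\,d\gamma+o(1),
\]
where $d$ is the displacement of the origin under $\gamma$. By (G1), the matrix coefficients of unit weight vectors orthogonal to the constants are $O(e^{-c'd})$, uniformly in the weights, for an absolute $c'>0$ \cite{CHH}. By Parseval's identity the same bound holds for the quadratic mean of $(a_1,\gamma a_1)$ over the $\gamma$ of displacement $d$. So the integral is $O(1)$. Letting $\Lambda\to\infty$ finishes the proof.
\end{proof}

We note two consequences. Taking $s_2=\bar s_1$, we get
\begin{equation}\label{eq:mixw}
\eta\|\ww^2*a\|_{\bar4}\le o(1)\|a\|_{\bar4}+C\|a\|_{\bar1}.
\end{equation}
Next, the resolvent identity, \eqref{eq:iota} and \eqref{eq:H} give
\begin{equation}\label{eq:kappa}
(z_1-z_2)\kappa_{12}=(R_0(s_1)-R_0(s_2))(x,x)+o(1).
\end{equation}
As a function of $z_2$, $\kappa_{12}$ is holomorphic and $O(1/\eta)$ for $|z_2-z_1|\le|\im z_1|/2$. So if \eqref{eq:H} holds at $s_1$, and at a point $s_2$ with $|s_1-s_2|\asymp\theta\eta$ for a small fixed $\theta$, then
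\begin{equation}\label{eq:k11}
\eta|\kappa_{11}|\le C\theta+o(1).
\end{equation}

\subsection{Close to the critical line}\label{sec:close}
Put
\[
\Psi=\psi+g^{-1/2+3\ep}\eta^{-\ep},\qquad\Psi'=\psi+g^{-1/2+6\ep}\eta^{-\ep},\qquad Y'=(Y+\Psi)^2/\psi .
\]
Both $\Psi$ and $\Psi'$ grow at relative rate at least $\ep/\eta$ along characteristics, and $\Psi^2/\psi\ll\Psi'\ll\psi^{19/20}$.

\begin{lem}\label{lem:rates}
If $\eta\le g^{-\ep_1}$ and \eqref{eq:H} holds at $s=s_1$, then
\begin{align*}
\eta\|\nabla W\|_\far^2&\le o(1)Y^2+C\Psi^2,&\eta\|\DD W\|_\far&\le o(1)(Y+\Psi),\\
\eta\|\nabla W\|_\near^2&\le o(1)Z^2+CY'^2,&\eta\|\DD W\|_\near&\le(C\eta|\kappa_{11}|+o(1))(Z+Y').
\end{align*}
\end{lem}

\begin{proof}
We have $\mathcal N\ll\ww^2*\ww^2+g^{o(1)}\ww^2$. For the far norm of $\mathcal N^{1/2}$, apply \eqref{eq:mixw} to the columns of $\ww^2$, and bound their $L^1$ norms by \eqref{eq:ward}. For the near norm, $\ww^2*\ww^2(x,y)\le\|\ww(x,\cdot)\|_4^2\|\ww(y,\cdot)\|_4^2$ gives
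\[
\|(\ww^2*\ww^2)^{1/2}\|_\near^2\ll A\|\ww\|_\far^4\ll Y'^2/\eta .
\]
By \eqref{eq:pt} this proves the gradient bounds, and disposes of every term of \eqref{eq:drift} except $R\VV[W]R$.

By \eqref{eq:ward} and \eqref{eq:H}, $\|R\dd^*\|_{2\to8}\ll\eta^{-5/8}$. Apply \eqref{eq:pt2} with $\rr^2\ll\pp^2+\ww^2$. For the first part use $\|\omega\|_8\ll\|\ww\|_8$, and for the second use Cauchy-Schwarz. We get
\[
\|R\VV[W]R\|_\far\ll g^{o(1)}\eta^{-5/8}\|\ww\|_\far+\eta^{-5/8}A^{3/8}\|\omega\|_{\bar4}\|\ww\|_\far .
\]
The last term is $O(\eta^{-1}\psi^{21/20})$, as required.

For the near norm, note that $\sup\omega\ll\|\omega\|_4\ll\eta^{-1/4}$, so the rows of $\rr$ have $L^2$ norm $O(\eta^{-5/8})$. By Cauchy-Schwarz, the terms with a factor $P$ have near norm $\prec\eta^{-5/8}(Z+\psi_0)$. This leaves $W\VV[W]W$. The part $1/A$ of the weight $\Omega$ is covered by the far norm of $R\VV[W]R$. For the rest, unfolding $B$ writes $W\VV[W]W(x,x\alpha)$ as a sum of two terms of the form
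\[
\int_\HH B_0(\beta)\,\TT_{\alpha\beta}a_\beta(x)\,d\beta .
\]
Here $\TT_{\alpha\beta}$ is a derivative of the operator of Lemma~\ref{lem:mix}, with $s_1=s_2$, and $a_\beta(u)\ll\ww(u,u\beta)$. Its kernel is $\ll\ww(x,u)^2+\ww(x\alpha,u\beta)^2$, so its norm on $L^4$ is $O(1/\eta)$ for all $\alpha,\beta$. On compact sets the norm is at most $C|\kappa_{11}|+o(1/\eta)$. Since $\int\Omega_0(\beta)\|a_\beta\|_{\bar4}d\beta\ll Z+\psi_0$, $B_0=o(\Omega_0)$ at infinity, and $\Omega_0(\alpha)$ is integrable, the last bound follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Apply \eqref{eq:ito} to $W$ and to $\Omega^{1/4}W$. Derivatives of $\Omega$ add only terms $\prec|W|$ to the gradient and $\prec|W|+|\nabla W|$ to the drift. Suppose \eqref{eq:H} and \eqref{eq:k11} hold, with $\theta$ small in terms of $k$ and $\ep$. By Lemma~\ref{lem:rates} and Young's inequality, for a small constant $c_2>0$,
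\begin{equation}\label{eq:lyap}
\Theta=(Y/\Psi)^{2k}+c_2(Z/\Psi')^k\quad\text{satisfies}\quad\eta\,\DD\Theta\le C-\tfrac\ep2\Theta .
\end{equation}

Let the target point have height $\eta_*<g^{-2\ep_1}$ at time $t$. On its characteristic, follow simultaneously the points which at time $t$ have heights $(1+\theta)^j\eta_*\le\frac12g^{-\ep_1}$, $j\ge0$. Start at time $t-\frac12g^{-\ep_1}$. Stop at once if the event in \eqref{eq:crude} occurs for one of them, and otherwise stop when \eqref{eq:H} first fails for one of them. At any time each of these points has another at distance $\asymp\theta\eta$. So \eqref{eq:k11}, and hence \eqref{eq:lyap}, holds for all of them until we stop.

Initially $\Theta\ll1$, so the mean of $\Theta$ on the event of not having stopped stays bounded. While the height of one point decreases by a factor $2$, the drift of its $\Theta$ adds at most $C$. Failure of \eqref{eq:H} requires $\Theta\gg\psi^{-k/20}$, so by the maximal inequality it has probability $O(\psi^{k/20})$ in that period. Summing the geometric series over periods and over points, we stop with probability $O(\psi(\eta_*)^{k/20})$, if $K$ in \eqref{eq:crude} is large enough. Together with \eqref{eq:crude}, this shows that for every $k$, and throughout the range of the proposition,
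\begin{equation}\label{eq:tail}
\Prob(Y+Z>\xi\Psi')\ll_k\xi^{-k}+\psi^k\qquad(\xi\ge1).
\end{equation}

It remains to control the exceptional event. Let $s'$ be the point of height $2^j\eta$ on the characteristic of $s$. Then $\|R(s)(x,\cdot)\|_2\ll2^j\|R(s')(x,\cdot)\|_2$. By the resolvent identity and \eqref{eq:ward}, $Y+Z\le1$ at $s'$ implies $Y+Z\ll2^j$ at $s$. So \eqref{eq:tail} at the points $s'$, and \eqref{eq:start}, show that all moments of $Y+Z$ are bounded. The proposition now follows from \eqref{eq:tail} and Cauchy-Schwarz.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rigid}}
Apply Lemma~\ref{lem:trace}, Proposition~\ref{prop:local} (for a slightly larger set of frequencies) and Cauchy's formula on discs of radius $\asymp\eta$. For $\eta\le T/2$ we get
\[
\eta\|\DD(cF)\|_{(k)}+\eta^2\|\nabla F\|^2_{(k)}\ll\eta^{-1}+g^{14\ep}.
\]
Integrating from \eqref{eq:start} and using the Burkholder-Davis-Gundy inequality gives
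\begin{equation}\label{eq:F}
\|F\|_{(k)}\ll\eta^{-1}+g^{15\ep}\qquad(-T/2\le t\le0).
\end{equation}
This extends to $\eta\le\eta'\asymp1/A$, because $F(s)-F(s')\ll(\eta'/\eta)(A+|F(s')|)$ by the spectral expansion.

A union bound over a fine grid shows that, off an event of probability $O(\sqrt\delta)+o(1)$, we have $|F|\le g^{16\ep}/\eta$ on $\mathcal S\cap\{\eta\ge1/g\}$. The standard passage from the Stieltjes transform to the counting function \cite[Chapter 11]{EY} gives a remainder $O(g^{17\ep})$. As $\ep$ and $\delta$ are arbitrary, Theorem~\ref{thm:rigid} follows.\qed

\section{Working with the martingale}\label{sec:mart}

In this section we prove Theorem~\ref{thm:main} when $g^\alpha\le L=o(g)$ for some $\alpha>0$. Take $\ep<\alpha/20$, and put $\lambda=\frac14+\tau^2$ and $\varrho=\varrho(\lambda)$. Consider points
\[
s_i=\tfrac12\pm i\tau+\zeta_i/L,
\]
with $\zeta_i$ in a compact subset of the right half plane. At these points $Y/\psi$ and $Z/\psi$ have bounded moments.

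By \S\ref{sec:close}, off an event of probability $o(1)$, \eqref{eq:H} holds at all times along any finite set of their characteristics, and we stop if it fails. Errors $o(\cdot)$ are understood in mean, uniformly in time. Proposition~\ref{prop:local} supplies the uniform integrability. By \eqref{eq:kappa} and \eqref{eq:k11}, up to $o(L)$ we may replace $\kappa_{12}$ by
\[
\kappa_{12}=\frac{\pi\varrho}{\tau(s_1+s_2-1)}\quad\text{if the signs are opposite},\qquad\kappa_{12}=0\quad\text{otherwise}.
\]

\subsection{A functional}
Unfolding $B$ gives, for bilinear pairings,
\[
\sum_a(\phi_1,\Delta_a\phi_2)(\phi_3,\Delta_a\phi_4)=\int_M\mathfrak q\Big(\prod_{i=1}^4\phi_i(v\gamma_i)\Big)dv .
\]
Here $\mathfrak q$ is a fixed functional in the variables $\gamma_i\in\HH$. It takes one derivative in each, sets $\gamma_1=\gamma_2$ at the origin and $\gamma_3=\gamma_4=\gamma$, and integrates against $B_0(\gamma)d\gamma$. As in Lemma~\ref{lem:rates}, large $\gamma$ are negligible, so locally uniform asymptotics may be inserted into $\mathfrak q$. Let
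\[
J=\mathfrak q\big(\varphi(\gamma_1,\gamma_3)\varphi(\gamma_2,\gamma_4)\big)=\mathfrak q\big(\varphi(\gamma_1,\gamma_4)\varphi(\gamma_2,\gamma_3)\big).
\]
This is the eigenvalue at $\lambda$ of the invariant operator $\dd^*(B_0\circ\dd\varphi\dd^*)\dd$. The jump of $R_0$ across the spectrum at $\lambda$ is $2\pi i\varrho\varphi$. So by \eqref{eq:V0}, $2\pi i\varrho J$ is the jump of $c$, namely $4i\lambda\tau/\pi$. For opposite signs this gives
\begin{equation}\label{eq:J}
J\kappa_{12}=\frac{2\lambda}{\pi(s_1+s_2-1)},\qquad\DD\kappa_{12}=J\kappa_{12}^2+o(L^2).
\end{equation}

\subsection{Moments of the kernel}
Write $\ave\cdot$ for the average over $x,u\in M$, and $C_{ij}=\kappa_{ij}\varphi(\alpha_i,\alpha_j)\varphi(\beta_i,\beta_j)$.

\begin{prop}\label{prop:wick}
Locally uniformly in $\alpha_i,\beta_i$, and with derivatives,
\begin{equation}\label{eq:four}
A^2\ave{\prod_{i=1}^4W_i(x\alpha_i,u\beta_i)}=C_{12}C_{34}+C_{13}C_{24}+C_{14}C_{23}+o(L^2),
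\end{equation}
\begin{multline}\label{eq:two}
A\ave{W_1(x\alpha_1,x\beta_1)W_2(x\alpha_2,x\beta_2)}\\
=\kappa_{12}\big(\varphi(\alpha_1,\alpha_2)\varphi(\beta_1,\beta_2)+\varphi(\alpha_1,\beta_2)\varphi(\beta_1,\alpha_2)\big)+o(L).
\end{multline}
\end{prop}

\begin{proof}
Derivatives in $\alpha_i,\beta_i$ obey the same upper bounds as the functions themselves. So it suffices to prove the formulas after averaging these points against smooth compactly supported densities. The dependence of the maps $\alpha\mapsto x\alpha$ on the surface then adds only $O(\ww)$ to gradients, and local averages of $O(\ww+|\nabla W|)$ to drifts, which is negligible.

Let $\Xi$ be the left side minus the main term, and let $n=2$ for \eqref{eq:four} and $n=1$ for \eqref{eq:two}. It suffices to show
\begin{equation}\label{eq:crit}
\DD\Xi=o(L^{n+1}),\qquad|\nabla\Xi|^2=o(L^{2n+1}).
\end{equation}
Indeed, at a time $t_0/L$ earlier on the characteristics we have $\Xi\ll(L/t_0)^n$ in mean, by Proposition~\ref{prop:local}. Apply It\^o's formula and then let $t_0\to\infty$.

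Write $\mathsf W_i=W_i(x\alpha_i,u\beta_i)$. By \eqref{eq:noise}, $\nabla W$ differs from $(-W\Delta_aW)_a$ by $\prec\ww+\psi_0$. So up to a negligible error, $\sum_a\partial_a\mathsf W_1\partial_a\mathsf W_2$ is $\mathfrak q$ applied to the kernel of $\TT\TT'$, where $\TT$ and $\TT'$ have kernels
\[
W_1(x\alpha_1,v\gamma_1)W_2(x\alpha_2,v\gamma_3),\qquad W_1(v\gamma_2,u\beta_1)W_2(v\gamma_4,u\beta_2).
\]
Each has Hilbert-Schmidt norm $O(A\psi^2)=O(L)$. By Lemma~\ref{lem:mix}, each is within $o(L)$ of a multiple of $\Pi$ in operator norm. So their product is within $o(L^2)$ of the product of these multiples in Hilbert-Schmidt norm. With \eqref{eq:J},
\begin{equation}\label{eq:cov}
\Big\|A\sum_a\partial_a\mathsf W_i\,\partial_a\mathsf W_j-\DD C_{ij}\Big\|_{\bar2}=o(L^2).
\end{equation}

Now apply $\DD$ to the left side of \eqref{eq:four}. The terms containing $\DD\mathsf W_i$ are $o(L^3)$ by Lemma~\ref{lem:rates}. Lemma~\ref{lem:mix} gives $A\ave{\mathsf W_k\mathsf W_l}=C_{kl}+o(L)$. So by \eqref{eq:cov} the cross terms are $\sum_{i<j}(\DD C_{ij})C_{kl}+o(L^3)$, where $\{k,l\}$ is the complementary pair. This is the first half of \eqref{eq:crit}.

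For the second half, let $q$ be a unit tangent vector. By the Ward identity and Lemma~\ref{lem:mix},
\[
\|R\Delta_qR\|_\HS^2=|\im z|^{-2}\Tr(\Delta_q\im R\,\Delta_q\im R)\ll L^2\|\rr^2\|_{2\to2}\ll L^3 .
\]
Also $\|\partial_qP\|_\HS\prec A^{1/2}$. As $g^\alpha\le L=o(A)$, we get $\|\partial_qW\|_{\bar2}=o(L^{1/2}\psi)$. By H\"older's inequality $\partial_q\Xi=o(L^{5/2})$, uniformly in $q$. This proves \eqref{eq:four}.

In \eqref{eq:two}, the terms containing $\DD W_i$ are $o(L^2)$, by Lemma~\ref{lem:rates} and $\kappa_{11}=o(L)$. The cross term is
\[
A^2\,\mathfrak q\ave{W_1(x\alpha_1,u\gamma_1)W_1(x\beta_1,u\gamma_2)W_2(x\alpha_2,u\gamma_3)W_2(x\beta_2,u\gamma_4)}+o(L^2).
\]
By \eqref{eq:four} and \eqref{eq:J} this is $\DD$ of the main term, up to $o(L^2)$. The gradient is, up to a negligible error, a sum of two terms like $-\int_Ma(x)(W\Delta_qW)(x\alpha,x\beta)dx$, with $\|a\|_2^2\ll L$. Such a term is $\ll\|\TT a\|_2\|q\|_2$, where $\TT$ is a derivative of an operator as in Lemma~\ref{lem:mix}, with $s_1=s_2$. It is therefore $o(L^{3/2})$, which proves \eqref{eq:crit}.
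\end{proof}

\subsection{The Gaussian limit}
Apply $\mathfrak q$ to \eqref{eq:two} and use Lemma~\ref{lem:trace}. This gives
\[
Q(s_1)=o(L),\qquad\sum_a\Phi_a(s_1)\Phi_a(s_2)=2J\kappa_{12}+o(L).
\]
By Cauchy's formula these may be differentiated in $s_1,s_2$.

Let $\mathsf F=(2s-1)F=-\pi cF/z$, and follow $cF$ along the characteristics for a time $t_0/L$. By \eqref{eq:F} its initial value is $O(L/t_0)$, and by Lemma~\ref{lem:trace} the drift contributes $o(L)$. Up to these errors, $\mathsf F(s)$ is the terminal value of a continuous martingale with integrand $(\partial_s\Phi_a)_a$. By \eqref{eq:J}, the covariation of two such martingales grows at the rate
\[
\frac{8\lambda}{\pi(s_1+s_2-1)^3}+o(L^3)=\DD\frac2{(s_1+s_2-1)^2}+o(L^3)
\]
for opposite signs, and at the rate $o(L^3)$ for equal signs. Since $\delta$ is arbitrary, these asymptotics hold in probability without stopping. Note that $\overline{\mathsf F(s)}=\mathsf F(\bar s)$. Apply the martingale CLT and let $t_0\to\infty$. We find that $L^{-1}\mathsf F(\frac12+i\tau+\zeta/L)$ converges, in finite dimensional distributions, to the circular complex Gaussian field with covariance $2/(\zeta_1+\bar\zeta_2)^2$. This field is
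\[
\int_0^\infty e^{-\zeta x}\sqrt{2x}\,d\mathsf B(x),
\]
where $\mathsf B$ is a complex Brownian motion with $\E|\mathsf B(1)|^2=1$.

Let $\mu$ be the eigenvalue counting measure minus the Weyl measure, in the variable $y=L(r-\tau)$. For $\im y<0$ its Stieltjes transform is $-iL^{-1}\mathsf F(\frac12+i\tau+iy/L)$, up to a function holomorphic across the real axis. By \eqref{eq:F}, this expression has mean modulus $O(1/|\im y|)$ for $|\im y|\le1$ and $|\re y|\le\sqrt L$.

Since $f$ decays rapidly in horizontal strips and $L\ge g^\alpha$, on good surfaces $N^*_{L,\tau}-\bar N=\int f\,d\mu+o(1)$, with $f$ smoothly cut off to $|y|\le\sqrt L$. The Helffer-Sj\"ostrand formula writes $\int f\,d\mu$ as the integral of the Stieltjes transform against a function which is $O(|\im y|(1+|y|)^{-2})$ and supported in $|\im y|\le1$. The bound in mean and holomorphy let us approximate this integral by finite sums, uniformly in $g$. Hence $N^*_{L,\tau}-\bar N$ converges in distribution to the same functional of the limiting field, which is
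\[
2\re\int_0^\infty\widehat f(x)\sqrt{2x}\,d\mathsf B(x).
\]
This is a centered Gaussian of variance $4\int_0^\infty x\widehat f(x)^2dx=\SigGOE(f)$.

\section{Slowly shrinking windows}\label{sec:slow}

We now assume $L\to\infty$ and $L=g^{o(1)}$.

\subsection{An approximation}
Regard $h$ as a function of $\lambda$. Multiply it by a smooth function of $L^2(\lambda-\frac14)$ which equals $1$ on $[-1,\infty)$ and $0$ on $(-\infty,-2]$, and call the result $\tilde h$. By \cite[Theorem 1.1]{HMT}, $N^*_{L,\tau}=\sum_j\tilde h(\lambda_j)$ with probability $1-o(1)$.

Write $\tilde h(\lambda)=\phi(\sqrt\lambda)$ with $\phi$ even. Each Schwartz seminorm of $\phi$ is $L^{O(1)}$. So we may choose $\Lambda=g^{o(1)}$, with $\Lambda/L\to\infty$, such that a smooth truncation of $\widehat\phi$ to $[-\Lambda,\Lambda]$ changes $\tilde h$ by at most $g^{-10}(1+\lambda)^{-10}$ on $[0,\infty)$. Call the new function $h_1(r)$. By the Paley-Wiener theorem, $\widehat h_1$ is supported in $[-\Lambda,\Lambda]$.

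The trace formula gives
\begin{equation}\label{eq:trivial}
\sum_j(1+\lambda_j)^{-10}\ll g\log(2+1/\sys),
\end{equation}
and shows that $N^*_{L,\tau}-\bar N-S\to0$ in probability, where
\[
S=\sum_\gamma H(\ell_\gamma),\qquad H(x)=\sum_{j\ge1}\frac{x\,\widehat h_1(jx)}{\sinh(jx/2)}\ll\log(2+1/x).
\]
Here $\gamma$ runs over primitive unoriented closed geodesics. Let $\E_{\rm Pois}$ denote expectation when the lengths are replaced by the Poisson process of intensity $d\nu_{MP}=2\sinh^2(x/2)dx/x$.

\begin{lem}\label{lem:poly}
For each $k$, we have $\EWp(S^k)=\E_{\rm Pois}(S^k)+O(\Lambda^{C_k}/g)$.
\end{lem}

\begin{proof}
We follow the treatment of the first moment in \cite{HMT}. Freeze $h_1$ and let the genus vary. Constants $C$ may depend on $k$.

We use \cite[Theorem 4.2 and Lemma 4.18]{HMT}, restated in \cite[Theorems 2.5 and 2.6]{six}. For $n,j,|\mathbf x|\le K$ and $g\ge K^C$, the ratios of Weil-Petersson volumes
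\[
e^{-|\mathbf x|/2}\frac{V_{g,n}(\mathbf x)}{V_{g,n}},\qquad\frac{V_{g-1,n+2}}{V_{g,n}},\qquad\frac{4\pi^2(2g-2+n)V_{g,n}}{V_{g,n+1}}
\]
have expansions in $1/g$, with $j$-th coefficient at most $K^{Cj}$ and remainder after $j$ terms at most $K^{Cj}g^{-j}$. Multiply $O(K)$ of these, as in \cite[Corollary 4.1]{HMT}. We find that for $a,n,|\mathbf x|\le2K$ and $n\le2a$, the ratio $V_{g-a,n}(\mathbf x)/V_g$ is a polynomial in $1/g$ of degree at most $K$, up to an error $K^{CK}g^{-K}$.

Expand $S^k$ as a sum over $k$-tuples of geodesics of length at most $\Lambda$. Each tuple fills a subsurface, which has $|\chi|\ll\Lambda$ by the isoperimetric inequality. So it is cut out by at most $K$ geodesics of total length at most $K$, for a suitable integer $K\asymp\Lambda$.

Put $m=2g-2$. Suppose first that all the pieces of $X$ cut along these geodesics have $|\chi|<m-K$. By \cite[Lemma 3.2]{Mir} and \cite[Theorem 1.2]{MZ}, a piece with $|\chi|=m_i$ has volume $\ll(4\pi^2)^{m_i}m_i!\,e^{|\mathbf x|/2}$, while $V_g\gg g^{-2}(4\pi^2)^mm!$. By the integration formula, such a multicurve exists with probability at most
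\[
K^{CK}g^2\sum_{K<j<m-K}\binom mj^{-1}\le K^{CK}g^{3-K}.
\]
There are $O(ge^\Lambda)$ geodesics of length at most $\Lambda$. So by Cauchy-Schwarz these tuples contribute at most $K^{CK}g^{C-K/2}$.

For the other tuples, let $X'$ be the large piece, and sum first over the tuples with a given $X'$. The result depends only on $X\setminus X'$, a union of bordered surfaces and simple curves with $|\chi|\le K$. There are at most $K^{CK}$ topological types. For each, the sum is at most $e^{C\Lambda}\log^k(2+1/\sys(X\setminus X'))$, so its absolute integral over the moduli of $X\setminus X'$ is at most $K^{CK}$. The integration formula now gives a polynomial $P$ of degree at most $K$ with
\[
|\EWp(S^k)-P(1/g)|\le K^{CK}g^{C-K/2}\le1/g\qquad(g\ge K^C).
\]
As this holds for every $k$, the Mirzakhani-Petri theorem \cite{MP}, applied as in \cite[\S3.3]{RW}, identifies $P(0)=\E_{\rm Pois}(S^k)$.

By \eqref{eq:trivial}, $\EWp|S|^k\ll g^k$. So $x^kP(x)$ is $O(1)$ at the points $x=1/g$ with $g\ge K^C$. By Markov's inequality for polynomials it is $O(1)$ on all of $[0,K^{-C}]$, and its derivative of order $k+1$ is at most $K^{O_k(1)}$ there. Taylor's formula gives $|P(x)-P(0)|\le K^{O_k(1)}x$.
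\end{proof}

\subsection{The Poisson cumulants}
By Campbell's formula, the $m$-th cumulant of $S$ in the Poisson model is $\int H^md\nu_{MP}$. We have $\widehat h_1=\widehat h+O(g^{-10})$, and both are supported in $[-\Lambda,\Lambda]$. So for $m\ge2$ we may replace $h_1$ by $h$ at a cost $o(1)$. The limit is then $\SigGOE(f)$ for $m=2$ \cite[Lemma 5.2]{RGOE}, and $0$ for $m\ge3$ \cite[\S3.4]{RW}. For $m=1$,
\[
\int H\,d\nu_{MP}=h_1(i/2)+\int_0^\infty\widehat h_1(x)\Big(\sum_{j\ge2}\frac{2\sinh^2(x/2j)}{j\sinh(x/2)}-2e^{-x/2}\Big)dx .
\]
The bracket is $\frac12+O(e^{-x/6})$, so
\begin{equation}\label{eq:mean}
\int H\,d\nu_{MP}=h_1(i/2)+\tfrac14h_1(0)+O(1/L)=h_1(i/2)+O(1/L).
\end{equation}
The same formula holds with $h$ in place of $h_1$, which justifies the remark after Corollary~\ref{cor:main}.

Since $h_1(i/2)=O(g^{-10})$, Lemma~\ref{lem:poly} shows that all moments of $S$ tend to those of a centered Gaussian of variance $\SigGOE(f)$. This settles the case $L=g^{o(1)}$.

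Every subsequence of genera has a further subsequence along which $\log L/\log g$ converges. If the limit is zero we use this section, and otherwise \S\ref{sec:mart}. Theorem~\ref{thm:main} is proved.

\end{document}
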